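\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ghdim}{gh.dim.}
\DeclareMathOperator{\gldim}{gl.dim.}
\DeclareMathOperator{\pdim}{proj.dim.}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\tr}{tr}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sn}{\mathbb{S}_{n}}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\ideal}[1]{\mathfrak{#1}}
\newcommand{\hw}{\mathbin{\widehat{\wedge}}}

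\begin{document}

\title[Finite global dimension and higher real $K$-theories]
{Ring spectra of finite global dimension and higher real $K$-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that finite global dimension characterizes the higher real
$K$-theories of Hopkins and Miller. A $T(n)$-local commutative
$S$-algebra with Noetherian homotopy ring, whose homotopy groups
modulo a type $n$ complex are finite, has finite global dimension if
and only if it is a finite product of homotopy fixed point spectra of
finite groups acting on Lubin--Tate theories. With no Noetherian
hypothesis, the $T(n)$-localization of a connective commutative
$S$-algebra of fp type $n$ and finite global dimension is such a
product. We deduce a mass formula for the groups that occur, and a
classification at height one.
\end{abstract}

\maketitle

\section*{Introduction}

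Hovey and Lockridge~\cite{HL} attach to an $S$-algebra $R$ a global
dimension and a ghost dimension. These measure how long a composite
of module maps that vanish on homotopy groups can be without being
null. They can be finite when the coefficient ring is very singular.
This happens for $KO$, $ko$ and $tmf$, in each case because of finite
descent from a ring spectrum with regular coefficients. The converse
problem, of saying what finite global dimension implies, is taken up
at the end of~\cite{HL}, where it is shown that $R_{*}$ need not even
be Gorenstein. In commutative algebra that problem is solved by the
theorems of Auslander--Buchsbaum--Serre and Cohen, which together list
the complete Noetherian local rings of finite global dimension.

The purpose of this paper is to give such a list in chromatic homotopy
theory, for the ring spectra that are as small as their height allows.
Fix a prime $p$ and a height $n\geq 1$. Call a $T(n)$-local spectrum
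locally finite if its smash product with a type $n$ complex has finite
homotopy groups. We prove in Theorem~\ref{thm-local} that a locally
finite $T(n)$-local commutative $S$-algebra $A$ with $A_{*}$
Noetherian has finite global dimension if and only if
\[
A\simeq \prod_{i=1}^{m} E(k_{i},\Gamma_{i})^{hG_{i}},
\]
where the $E(k_{i},\Gamma_{i})$ are Lubin--Tate theories of finite
fields and the $G_{i}$ are finite groups of automorphisms. The higher
real $K$-theories are thus singled out by conditions that do not
mention formal groups or group actions.

Our second theorem concerns connective analogues of $ko$ and $tmf$,
and it has no Noetherian hypothesis. Let $R$ be a connective
commutative $S$-algebra of fp type $n$ in the sense of Mahowald and
Rezk~\cite{MR}. We prove in Theorem~\ref{thm-connective} that if $R$
has finite global dimension, then $L_{T(n)}R$ is a product as above.
In particular $L_{T(n)}R\simeq L_{K(n)}R$. Mahowald and Rezk
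conjectured that fp spectra satisfy the telescope conjecture, which
fails for general commutative $S$-algebras~\cite{BHLS}, and this
proves their conjecture for such $R$ at the top height. When
$\pi_{0}R=\Z_{p}$, the ring $R_{*}\otimes\Q$ is polynomial on $n$
generators, of degrees $2w_{1},\dotsc,2w_{n}$ say, and we show that
\[
\sum_{i}\frac{[k_{i}:\F_{p}]}{|G_{i}|}
=\frac{(p-1)(p^{2}-1)\dotsm(p^{n-1}-1)}{w_{1}w_{2}\dotsm w_{n}}.
\]
For $tmf$ this is the Eichler--Deuring mass formula. When $n=1$ we
recover $R$ itself. For instance, at the prime $2$ it is a form of
$ku$ or of $ko$.

That higher real $K$-theories have finite global dimension follows
from the descent theorem of Mathew and Meier~\cite{MM} and the method
of~\cite{HL}. We know of no earlier converse. The closest results
known to us are of three kinds. Schw\"anzl, Vogt and
Waldhausen~\cite{SVW} and Devalapurkar~\cite{Dev} rule out the ramified
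extensions obtained by adjoining $p$th roots of unity. Lee and
Pstr\k{a}gowski~\cite{LP} describe the locally finite $K(n)$-local
spectra up to thick subcategories, without ring structures. Finally,
the chromatic Nullstellensatz of Burklund, Schlank and Yuan~\cite{BSY}
provides a map from any nonzero $T(n)$-local commutative $S$-algebra
to a Lubin--Tate theory. That theorem is our starting point, and our
task is to show that the map is a finite Galois extension of a direct
factor.

We state the theorems in Section~\ref{sec-statements}. In
Section~\ref{sec-points} we attach a Hopf algebra to a map into a
Lubin--Tate theory, and use a trace formula of Larson and
Radford~\cite{LR} to show that everything follows if its Euler
characteristic is $1$. An Euler characteristic can be computed in
characteristic zero. We do this for Noetherian $S$-algebras in
Section~\ref{sec-Noetherian}, using a theorem of Mathew~\cite{Mat},
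and for connective ones in Section~\ref{sec-connective}.
Section~\ref{sec-examples} contains the applications. We do not know
whether the Noetherian hypothesis in the first theorem is necessary,
and we have no classification without local finiteness.

\section{Higher real $K$-theories}\label{sec-statements}

In this section we fix notation, state the two theorems, and prove the
easy implication.

A map in the derived category $\cat{D}(R)$ is a \textbf{ghost} if it
is zero on homotopy groups. A module $X$ has $\pdim X\leq m$ if every
composite of $m+1$ ghosts out of $X$ is null. The supremum of
$\pdim X$ over all $X$ is $\gldim R$, and the supremum over compact
$X$ is $\ghdim R$. If $X$ is a retract of a $j$-fold extension of
modules of projective dimension at most $m$, then $\pdim X<j(m+1)$. If
$\ghdim R\leq N$, then any composite of $N+1$ ghosts is phantom. All
this is in~\cite[Section~1]{HL}. We write $M/(z_{1},\dotsc,z_{s})$
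for the Koszul module, an iterated cofiber. Terms such as field,
local and finite length are used in the graded sense.

Using~\cite{HS}, choose generalized Moore spectra $V_{0}=S_{(p)}$,
$V_{1},\dotsc,V_{n+1}$, where $V_{j+1}$ is the cofiber of a self-map
$f_{j}$ of $V_{j}$ inducing $v_{j}^{a_{j}}$, and $v_{0}=p$. Put
$V=V_{n}$ and $T(n)=f_{n}^{-1}V$. We write $\hw$ for the
$T(n)$-localized smash product.

\begin{definition}
A $T(n)$-local spectrum $A$ is \textbf{locally finite} if
$\pi_{i}(V\wedge A)$ is finite for every $i$. A connective
$p$-complete spectrum $R$ has \textbf{fp type at most $n$} if the
total group $\pi_{*}(V_{n+1}\wedge R)$ is finite.
\end{definition}

If $R$ has fp type at most $n$, then each $\pi_{i}R$ is a finitely
generated $\Z_{p}$-module and $L_{T(n)}R$ is locally finite. This
localization is nonzero when the fp type is exactly $n$.

Let $E(k,\Gamma)$ be the Lubin--Tate theory of a formal group $\Gamma$
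of height $n$ over a perfect field $k$ of characteristic $p$. By the
Goerss--Hopkins--Miller theorem~\cite{GH,Lur}, it is determined as a
commutative $S$-algebra by its homotopy ring and formal group, and the
space of maps between two such theories is the discrete set of maps of
pairs $(k,\Gamma)$.

\begin{definition}
A \textbf{higher real $K$-theory} is a commutative $S$-algebra
$E(k,\Gamma)^{hG}$, where $k$ is finite and $G$ is a finite subgroup
of $\Aut(k,\Gamma)$. The \textbf{inertia subgroup} $G_{0}$ consists of
the elements of $G$ that act trivially on $k$.
\end{definition}

For $E=E(k,\Gamma)$ with $k$ perfect and $G$ finite, the map
$E^{hG}\to E$ is a faithful Galois extension and satisfies descent in
the following strong form~\cite{MM}:
\begin{equation}\label{eq-descent}
E\wedge_{E^{hG}}E\simeq\prod_{G}E,\qquad
\thick(E)=\thick(E^{hG})\ \text{ in }\cat{D}(E^{hG}).
\end{equation}

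\begin{theorem}\label{thm-local}
The following are equivalent for a $T(n)$-local commutative
$S$-algebra $A$.
\begin{enumerate}
\item $A$ is locally finite, $A_{*}$ is Noetherian, and
$\gldim A<\infty$.
\item $A$ is locally finite, $A_{*}$ is Noetherian, and
$\ghdim A<\infty$.
\item $A$ is a finite product of higher real $K$-theories.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-connective}
Suppose $R$ is a commutative $S$-algebra of fp type at most $n$ with
$\ghdim R<\infty$. Then $L_{T(n)}R\simeq L_{K(n)}R$, and this is a
finite product of higher real $K$-theories.
\end{theorem}

In Theorem~\ref{thm-local}, (1) obviously implies (2). We check now
that (3) implies (1). Let $A=E^{hG}$. It is locally finite
by~\eqref{eq-descent}. Also by~\eqref{eq-descent}, any $A$-module $M$
is built from $M\wedge_{A}E$ in a number of steps independent of $M$.
Since $M\wedge_{A}E$ has projective dimension at most $n$ over $E$,
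and $E$ is compact over $A$, we get $\gldim A<\infty$.

Next choose a $G$-invariant system of parameters
$p,t_{1},\dotsc,t_{n-1}$ of $\pi_{0}E$ and an invariant unit $w$ of
positive degree. The homotopy fixed point spectral sequence has a
horizontal vanishing line on a finite page, and $|G|$ kills its
positive filtrations. So after passing to powers we can lift the
$t_{i}$ and $w$ to $A_{*}$. Then $E_{*}$ is finite over
$\Z_{p}[[t_{1},\dotsc,t_{n-1}]][w^{\pm1}]$, and so is $A_{*}$ because
$A\in\thick(E)$. Hence $A_{*}$ is Noetherian.

\section{Points}\label{sec-points}

We now reduce both theorems to the computation of an Euler
characteristic. Throughout this section $A$ is a $T(n)$-local
commutative $S$-algebra.

For a perfect ring $P$ of characteristic $p$, let $S_{W(P)}$ be its
ring of spherical Witt vectors~\cite[Section~5.2]{Lur}. As a spectrum
it is the $p$-completion of a wedge of copies of $S^{0}$. Given an
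algebraically closed field $L$ of characteristic $p$, put $W=W(L)$ and
$A_{L}=A\hw S_{W}$. Let $E=E(L)$ be the Lubin--Tate theory of the
Honda formal group over $L$, so that
\[
E_{*}=W[[u_{1},\dotsc,u_{n-1}]][u^{\pm1}],
\]
and let $\Sn$ be the automorphism group of that formal group. A
\textbf{point} of $A$ is such a field $L$ together with a map
$x\colon A_{L}\to E$ of commutative $S_{W}$-algebras. The chromatic
Nullstellensatz~\cite{BSY} states that every nonzero $T(n)$-local
commutative $S$-algebra maps to some $E(L)$, and so has a point.

Given a point, define
\[
C=E\hw_{A_{L}}E,\qquad
H=C\hw_{E\hw_{S_{W}}E}E\simeq E\hw_{E\hw_{S_{W}}A_{L}}E.
\]
Write $\eta_{L},\eta_{R}\colon E\to C$ for the two units and
$\mu\colon C\to E$ for the multiplication. The second description
shows that $H$ is the suspension of an augmented commutative
$E$-algebra. So $H$ is a commutative Hopf algebra in the homotopy
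category of $T(n)$-local $E$-modules.

Suppose that $E$ is dualizable as a $T(n)$-local $A_{L}$-module. Then
$C$ is a compact $E$-module through either unit, so it is a finite
product of algebras $C^{\alpha}$ with $\pi_{0}C^{\alpha}$ local. Recall
from~\cite{DH} that $\pi_{*}(E\hw_{S_{W}}E)$ is the ring of continuous
functions $\Sn\to E_{*}$. Its map to $\pi_{*}C^{\alpha}$ sends each
idempotent to $0$ or $1$. Since $\pi_{*}C^{\alpha}$ is separated, that
map factors through evaluation at some $g_{\alpha}\in\Sn$. Thus
\begin{equation}\label{eq-units}
\eta_{R}=\eta_{L}\circ g_{\alpha}\ \text{ in }\pi_{*}C^{\alpha},
\qquad H\simeq\prod_{g_{\alpha}=1}C^{\alpha}.
\end{equation}

A compact $E$-module has an Euler characteristic $\chi$, which is its
even rank minus its odd rank after base change to any residue field of
$E_{*}$. This integer is also its categorical dimension.

\begin{definition}
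A point is \textbf{simple} if $E$ is dualizable as a $T(n)$-local
$A_{L}$-module and $\chi(H)=1$.
\end{definition}

\begin{theorem}\label{thm-simple}
If $A$ is locally finite and all of its points are simple, then $A$ is
a finite product of higher real $K$-theories.
\end{theorem}

We need a version of the trace formula of Larson and
Radford~\cite{LR}.

\begin{lemma}\label{lem-trace}
Suppose $H$ is a dualizable commutative Hopf algebra in a symmetric
monoidal category, with counit $\epsilon$. There is a map
$\delta\colon\mathbf{1}\to H$ such that $\epsilon\delta=\dim H$ and
multiplication by $\delta$ is the map $\delta\epsilon\colon H\to H$.
\end{lemma}

\begin{proof}
We use generalized elements, and write elements of $H\otimes H$ as
functions $F(g,y)$ on a group. Make $H\otimes H$ a dualizable
$H$-module through the variable $g$. It has the $H$-algebra
automorphism $\sigma$ given by $(\sigma F)(g,y)=F(g,gy)$. Let $m_{F}$
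be multiplication by $F$, and define an $H$-linear map
$\tau\colon H\otimes H\to H$ by $\tau(F)=\tr(m_{F}\sigma)$. Put
$\delta=\tau(1)$. Base change along $\epsilon$ turns $\sigma$ into the
identity, so $\epsilon\delta=\dim H$.

Since $\sigma m_{F}=m_{\sigma F}\sigma$, cyclicity of the trace gives
$\tau(FF')=\tau((\sigma F)F')$. Therefore the two maps
$H\otimes H\to H$ given by
\[
a\otimes b\mapsto\tau\bigl(a(y)b(y)\bigr),\qquad
a\otimes b\mapsto\tau\bigl(a(y)b(gy)\bigr)
\]
are equal. Precompose them with the map $H\to H\otimes H$ that takes
$f$ to the function $(y,z)\mapsto f(zy^{-1})$. The first becomes
$f\mapsto\epsilon(f)\delta$, and the second becomes
$f\mapsto\tau(f(g))=f\delta$.
\end{proof}

\begin{proposition}\label{prop-split}
Given a simple point $x$, there is a finite subgroup $G\subset\Sn$ and
a decomposition $A_{L}\simeq E^{hG}\times A'$ such that $x$ factors
through $E^{hG}$.
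\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem-trace} to $H$. As $\epsilon\delta=1$, the class
$\delta\in\pi_{0}H$ is idempotent, and $\epsilon$ identifies the factor
$\delta H$ with $E$. By~\eqref{eq-units}, $\mu\colon C\to E$ is then
the projection onto a direct factor.

We claim that $\eta_{L}\colon E\to C^{\alpha}$ is an equivalence for
every $\alpha$. Choose a map from $C^{\alpha}$ to a Lubin--Tate theory
$E'$, and let $\iota,s\colon E\to E'$ be its composites with $\eta_{L}$
and $\eta_{R}$. These are maps of Lubin--Tate theories, so they are
faithfully flat. The resulting map
\[
E'\wedge_{\iota,E}C\simeq E'\hw_{A_{L}}E\longrightarrow E'
\]
is the base change of $\mu$ along $s$. So it too is the projection
onto a direct factor. It factors through $E'\wedge_{E}C^{\alpha}$,
whose $\pi_{0}$ is local because $L$ is algebraically closed. Hence
$E'\wedge_{E}C^{\alpha}\simeq E'$, and the claim follows.

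The space $G$ of $A_{L}$-algebra endomorphisms of $E$ is the space of
$E$-algebra maps $C\to E$. By the claim it is discrete, with one
element for each $\alpha$, and that element acts on $E_{*}$ as
$g_{\alpha}$. Since $\chi(H)=1$, only one $g_{\alpha}$ is the
identity. So $G$ is a finite subgroup of $\Sn$, it acts on $E$ over
$A_{L}$, and $C\simeq\prod_{G}E$.

Let $Z$ be the fiber of $A_{L}\to E^{hG}$. Since $E$ is dualizable,
$E\hw_{A_{L}}E^{hG}\simeq C^{hG}\simeq E$, and so $E\hw_{A_{L}}Z=0$.
The dual $DE$ is a retract of $DE\hw E\hw DE$, so there are also no
nonzero maps from a suspension of $E$ to $Z$. By~\eqref{eq-descent},
both statements remain true with $E^{hG}$ in place of $E$. Thus
$E^{hG}$ is an idempotent $A_{L}$-algebra and
$A_{L}\simeq Z\vee E^{hG}$ as modules. This is the required
decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-simple}]
Split off a factor using Proposition~\ref{prop-split}. If the
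complement is nonzero, it maps to $E(L')$ for some extension $L'$ of
$L$, and over $L'$ we can split off another factor. The total length
of $\pi_{*}(V\wedge A_{L})$ over $W(L)$ in one period of $f_{n}$ is
finite and independent of $L$. So this process stops, and for some $L$
we have
\begin{equation}\label{eq-geometric}
A_{L}\simeq\prod_{i}E(L)^{hG_{i}},\qquad G_{i}\subset\Sn .
\end{equation}
As $V\wedge A$ is a retract of $V\wedge A_{L}$, it follows that $A$ is
$K(n)$-local.

It remains to descend to finite fields. Choose an open normal subgroup
$U\subset\Sn$ of the extended Morava stabilizer group $\mathbb{G}_{n}$
that meets every $G_{i}$ trivially, and put $Q=\mathbb{G}_{n}/U$. The
spectrum $D=E_{n}^{hU}$ of~\cite{DH} is a faithful $K(n)$-local
$Q$-Galois extension of the sphere~\cite[Section~5.4]{Rog}. In
particular it is $K(n)$-locally dualizable, and
$D\hw E\simeq\prod_{Q}E$ with $\Sn$ translating the index set. Put
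$A'=L_{K(n)}(A\wedge D)$. This is locally finite. Each $G_{i}$ acts
freely on $Q$, so $A'_{L}$ is a finite product of copies of $E$.

For every generalized Moore spectrum $V'$ of type $n$, the groups
$\pi_{*}(V'\wedge A')$ are therefore finite and even. Passing to the
limit shows that $A'$ is even, and so complex orientable. The homotopy
of the Koszul module $A'/(p,v_{1},\dotsc,v_{n-1})$ becomes a finite
product of copies of $L[u^{\pm1}]$ after extension of scalars to $L$.
Since $A'$ is complete, it follows that $p,v_{1},\dotsc,v_{n-1}$ is a
regular sequence in $A'_{*}$, with quotient a finite product of rings
$k[u^{\pm1}]$ for finite fields $k$. So each local factor of $A'$ is
even periodic, and its formal group is a universal deformation. It is
therefore a Lubin--Tate theory $E(k,\Gamma)$.

Finally, $A\to A'$ is $K(n)$-locally $Q$-Galois, so
$A\simeq(A')^{hQ}$. Each $Q$-orbit of local factors contributes
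$E(k,\Gamma)^{hG}$, where $G$ is the stabilizer of one factor. The
Galois condition implies that $G$ acts faithfully on that factor.
\end{proof}

\section{Noetherian $S$-algebras}\label{sec-Noetherian}

The goal of this section is to finish the proof of
Theorem~\ref{thm-local}. We assume that $A$ is $T(n)$-local and locally
finite, that $A_{*}$ is Noetherian, and that $\ghdim A=N<\infty$. We
must show that every point of $A$ is simple.

\begin{lemma}\label{lem-complete}
For every algebraically closed $L$, the algebra $A_{L}$ is a finite
product of algebras $B$ with the following properties.
\begin{enumerate}
\item $B_{*}$ is Noetherian and has a unit of positive even degree.
\item $\pi_{0}B$ is a complete local ring with residue field $L$ and
Krull dimension at most $n$.
\item If $z_{1},\dotsc,z_{s}$ generate the maximal ideal of $\pi_{0}B$,
then $B/(z_{1},\dotsc,z_{s})$ and $V\wedge B$ generate the same thick
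subcategory of $\cat{D}(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove this for $A$, with finite residue fields. The module
$\pi_{*}(V\wedge A)$ is finitely generated over $A_{*}$. It has finite
length over $A_{*}[f_{n}^{\pm1}]$, which acts through a finite
$A_{*}$-algebra. So it has finite length over $A_{*}$. Being periodic
and degreewise finite, it is supported at maximal ideals whose residue
fields have the form $k[w^{\pm1}]$ with $k$ finite. Let $J$ be the
intersection of these ideals, and let $Y$ be the Koszul module on
finitely many even elements that generate $J$ up to radical. They act
nilpotently on $V\wedge A$, so $V\wedge A\in\thick(Y)$.

For $j<n$, the module $V_{j}\wedge Y$ has homotopy of finite length,
and so does its ring of endomorphisms. By Fitting's lemma it is the sum
of a part on which $f_{j}$ is nilpotent and a part on which $f_{j}$ is
invertible. The second part is $T(n)$-acyclic. It is also
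$T(n)$-local, being compact over $A$, so it is zero. By induction on
$j$ we get $Y\in\thick(V\wedge Y)\subset\thick(V\wedge A)$.

Thus completion at $J$ agrees with completion at $V$ on $A$-modules.
Since $A$ is $T(n)$-local, $A_{*}$ is $J$-adically complete, and so is
a product of complete local rings with units of positive even degree.
For $j<n$, the map $f_{j}$ acts topologically nilpotently on
$\pi_{*}(V_{j}\wedge A)$, so taking its cofiber lowers the dimension of
the support by at most one. Hence $\dim\pi_{0}A\leq n$.

The ring $\pi_{*}A_{L}$ is the $J$-adic completion of
$A_{*}\otimes_{\Z_{p}}W$, and it inherits all of these properties.
\end{proof}

The field $L$ may be transcendental, so we must show that our bound on
ghosts survives extension to $L$. For a perfect $\F_{p}$-algebra $P$,
let $\cat{K}(P)$ be the thick subcategory of
$\cat{D}(A\wedge S_{W(P)})$ generated by $V\wedge A\wedge S_{W(P)}$.
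We identify $\cat{K}(L)$ with
$\thick(V\wedge A_{L})\subset\cat{D}(A_{L})$.

\begin{lemma}\label{lem-specialize}
Any composite of $N+1$ ghosts between objects of $\cat{K}(L)$ is null.
\end{lemma}

\begin{proof}
The statement holds for a finite field $\F_{q}$ in place of $L$.
Indeed, objects of $\cat{K}(\F_{q})$ are compact over $A$, and
restriction along a finite \'etale extension is faithful.

Suppose $M_{0}\to\dotsb\to M_{N+1}$ is a sequence of ghosts in
$\cat{K}(L)$ with nonzero composite. It is obtained by base change
from $\cat{K}(P)$, where $P\subset L$ is the perfection of a smooth
$\F_{p}$-domain. The rings $W_{r}(P)$ are coherent, being colimits of
Noetherian rings along flat maps. So the homotopy groups of any object
of $\cat{K}(P)$ are periodic, and each is a finitely presented
$W_{r}(P)$-module for some $r$.

After inverting one element of $P$, we may therefore assume that all
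homotopy groups of the $M_{i}$ and of the mapping module
$F(M_{0},M_{N+1})$ are finite sums of modules $W_{j}(P)$. These groups
then commute with base change to any perfect field, and they inject
into their base changes to $L$. In particular our maps are ghosts over
$P$, and remain so at every closed point $P\to\F_{q}$. Their composite
is a nonzero element of a sum of modules $W_{j}(P)$. As $P$ is reduced
and Jacobson, it is nonzero at some closed point. This contradicts the
first paragraph.
\end{proof}

The next proposition tests ghosts on Koszul modules, an idea also used
in~\cite{OS}.

\begin{proposition}\label{prop-compact}
If $B$ is a factor as in Lemma~\ref{lem-complete}, then every
$B$-module with finitely generated homotopy is compact.
\end{proposition}

\begin{proof}
Let $F$ be in $\thick(V\wedge B)$. Each element of $F_{*}$ extends to a
map from a suspension of $B/(z_{1}^{t},\dotsc,z_{s}^{t})$ for large
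$t$. So a finite sum of such modules maps to $F$ surjectively on
homotopy, and the map from $F$ to the cofiber is a ghost in
$\cat{K}(L)$. Iterate this $N+1$ times. By
Lemma~\ref{lem-specialize}, $F$ is a retract of an $(N+1)$-fold
extension of sums of Koszul modules, each of projective dimension at
most $s$. Hence $\pdim F<c$, where $c=(N+1)(s+1)$ is independent of
$F$.

Now let $M_{*}$ be finitely generated. Covering $c$ times by finitely
generated free modules, we obtain a composite $g\colon M\to Y$ of $c$
ghosts whose fiber is compact, with $Y_{*}$ finitely generated. It is
enough to prove that $g=0$.

Let $I$ be the injective hull of $L$ over $\pi_{0}B$. Let $Y^{\vee}$ be
the Matlis dual of $Y$, which represents the functor
$X\mapsto\Hom(\pi_{0}(X\wedge_{B}Y),I)$. It is a torsion module, and
$Y\simeq Y^{\vee\vee}$ because $\pi_{0}B$ is complete. The torsion part
of $M$ is a filtered colimit of modules
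$F_{\beta}\in\thick(V\wedge B)$. Therefore
\[
[M,Y]\cong\Hom\bigl(\pi_{0}(M\wedge_{B}Y^{\vee}),I\bigr)
\cong\lim_{\beta}\,[F_{\beta},Y].
\]
The map $g$ vanishes on every $F_{\beta}$ by the first paragraph, so
$g=0$.
\end{proof}

\begin{lemma}\label{lem-rational}
Suppose $\Lambda\to F$ is a map of rational commutative $S$-algebras.
Assume that $\Lambda_{*}$ is Artinian and local with a unit $w$ of
positive even degree, that $F_{*}$ is an even field with a unit of
degree $2$, and that $F$ is compact over $\Lambda$. Then $\Lambda_{*}$
is a field.
\end{lemma}

\begin{proof}
Lift a transcendence basis $\{t_{i}\}$ of the residue field of
$\pi_{0}\Lambda$. Localizing a free commutative algebra gives a map
$\Phi\to\Lambda$ with $\Phi_{*}=\Q(t_{i})[w^{\pm1}]$, and $F_{*}$ is a
union of \'etale extensions of $\Phi_{*}$. Replace $\Lambda$ by the
localization of $\Lambda\wedge_{\Phi}F$ at the kernel of the map to
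$F_{*}$. This does not change the length of $\Lambda_{*}$. The module
$F$ stays compact, as it is a direct factor of its own base change. So
we may assume that $\Lambda$ is an augmented $F$-algebra with
$\Lambda_{*}$ finite dimensional.

Mathew~\cite{Mat} proves that, for a rational commutative $S$-algebra
with Noetherian homotopy, thick subcategories of compact modules are
classified by their supports in the homotopy ring. Here there is one
prime, so $\Lambda\in\thick(F)$. Hence the $F$-based Adams spectral
sequence converges to $\Lambda_{*}$. Its $E_{2}$-term is the cohomology
of the finite dimensional Hopf superalgebra
$\pi_{*}(F\wedge_{\Lambda}F)$.

By Kostant's theorem~\cite{Kos}, after extension of scalars the dual
Hopf superalgebra is the semidirect product of a finite group $\Pi$
with the enveloping algebra of a Lie superalgebra $\ideal{g}$. Finite
dimensionality makes $\ideal{g}$ purely odd. So the $E_{2}$-term is
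the ring of $\Pi$-invariants in a polynomial ring on $\dim\ideal{g}$
generators of even total degree, and the spectral sequence collapses.
Since $\Lambda_{*}$ is finite dimensional, $\ideal{g}=0$ and
$\Lambda_{*}=F_{*}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-local}]
Let $x$ be a point. It factors through some $B$ as in
Lemma~\ref{lem-complete}. By part (3) of that lemma,
$E/(z_{1},\dotsc,z_{s})$ is nonzero with homotopy of finite length. So
$\pi_{0}B\to\pi_{0}E$ is local, and $E_{*}$ is finite over $B_{*}$ by
completeness. By Proposition~\ref{prop-compact}, $E$ is a compact
$B$-module. In particular it is dualizable, and $C=E\wedge_{B}E$.

Let $\ideal{q}$ be the kernel of $\pi_{0}B\to\pi_{0}E$. The quotient by
$\ideal{q}$ has dimension $n$, so $\ideal{q}$ is a minimal prime, and
$p\notin\ideal{q}$. The homotopy of $F=E\wedge_{B}B_{\ideal{q}}$ is the
graded fraction field of $E_{*}$. By Lemma~\ref{lem-rational},
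$\pi_{*}B_{\ideal{q}}$ is a field, and so
\[
\pi_{*}C_{\ideal{q}}\cong F_{*}\otimes_{\pi_{*}B_{\ideal{q}}}F_{*}.
\]
This ring is generated by the images of $\eta_{L}$ and $\eta_{R}$.
By~\eqref{eq-units} its factor $\pi_{*}H_{\ideal{q}}$ is a quotient of
$F_{*}$, and the augmentation shows that it is nonzero. Hence
$\chi(H)=1$. Theorem~\ref{thm-simple} now shows that (2) implies (3).
\end{proof}

\section{Connective $S$-algebras}\label{sec-connective}

We turn to Theorem~\ref{thm-connective}, where connectivity takes the
place of the Noetherian hypothesis. In this section $R$ is a
commutative $S$-algebra of fp type at most $n$ with
$\ghdim R=N<\infty$, and $A=L_{T(n)}R$. For a perfect field $L$ with
$W=W(L)$, let $R_{W}$ be the $p$-completion of $R\wedge S_{W}$. Its
homotopy is $R_{*}\otimes_{\Z_{p}}W$.

\begin{lemma}\label{lem-perfect}
Suppose $M$ is a connective $R_{W}$-module such that each $\pi_{i}M$ is
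finitely generated over $W$ and $V_{n+1}\wedge M$ is bounded above.
Then $M$ is compact.
\end{lemma}

\begin{proof}
Write $U=V_{n+1}$, and let $k$ be the quotient of $\pi_{0}R$ by its
Jacobson radical. We first show that $k\wedge_{R}k$ is bounded.
Starting from $M_{0}=k$, construct exact triangles
$P_{i}\to M_{i}\to M_{i+1}$ in which $P_{i}$ is a finite sum of
suspensions of $U\wedge R$ and $DU\wedge P_{i}\to DU\wedge M_{i}$ is
surjective on homotopy. This is possible because $U\wedge R$, and
inductively each $M_{i}$, has finite total homotopy. The map
$DU\wedge k\to DU\wedge M_{N+1}$ is a composite of $N+1$ ghosts, so it
is phantom, and it induces zero on $\pi_{*}(-\wedge_{R}k)$. Its fiber
is compact. Hence $DU\wedge k\wedge_{R}k$ is bounded, and so is
$k\wedge_{R}k$.

Now $U\wedge M$ has finite total length, so it is a finite extension of
suspensions of $k$-modules. Therefore $U\wedge M\wedge_{R}k$ is
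bounded, and so is $M\wedge_{R}k$. Our assumptions give $M$ a minimal
cell structure over each local factor of $R_{W}$, with finitely many
cells in each dimension. These cells are counted by
$\pi_{*}(M\wedge_{R}k)$, so there are finitely many in all.
\end{proof}

Descending induction on $j$, using the cofiber sequences of the
$f_{j}$, gives the estimate
\begin{equation}\label{eq-growth}
\len\pi_{i}(V_{j}\wedge R)=O(i^{\,n-j}),\qquad 1\leq j\leq n.
\end{equation}

Fix a point $x\colon A_{L}\to E$, and put $Q=W[1/p]$. The map
$R_{W}\to E$ factors through the connective cover $e$ of $E$. Let
$R'$ be the factor of $R_{W}[1/p]$, with $\pi_{0}R'$ local, through
which the map to $E[1/p]$ factors.

\begin{lemma}\label{lem-polynomial}
The ring $R'_{*}$ is polynomial over $Q$ on $r\leq n$ generators of
positive even degree.
\end{lemma}

\begin{proof}
Setting $u_{i}=0$ in $\pi_{0}e$ gives a map $R_{W}\to HW$. By
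Lemma~\ref{lem-perfect}, $HW$ is compact over $R_{W}$. So
$\pi_{*}(HQ\wedge_{R'}HQ)$ is a finite dimensional connected
commutative Hopf algebra over $Q$, and is therefore exterior on odd
generators. The $HQ$-based Adams spectral sequence converges to
$R'_{*}$, because $R'$ is connective and $\pi_{0}R'$ is local Artinian.
Its $E_{2}$-term is polynomial on generators of even nonnegative
degree, so it collapses. There is no generator in degree $0$, since
$\pi_{0}R'$ is finite dimensional. Finally, \eqref{eq-growth} with
$j=1$ bounds the rank of $\pi_{i}R$ by $O(i^{n-1})$, so $r\leq n$.
\end{proof}

\begin{proposition}\label{prop-connective}
The point $x$ is simple, and $r=n$.
\end{proposition}

\begin{proof}
Let $e'=e/(u_{1},\dotsc,u_{n-1})$, so that $e'_{*}=W[u]$. The homotopy
of $V_{n+1}\wedge e'$ is finitely generated over $e_{*}$ and vanishes
on inverting $u$, so it is bounded. By Lemma~\ref{lem-perfect}, $e'$ is
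compact over $R_{W}$. Its $T(n)$-localization
$E/(u_{1},\dotsc,u_{n-1})$ is therefore dualizable over $A_{L}$. The
thick subcategory it generates contains $V\wedge E$. Dualizability of
$E$ can be tested after smashing with $V$, so $E$ is dualizable.

The $E$-module $E\wedge_{R_{W}}e'$ is compact, so it is already
$T(n)$-local. It is thus $C/(\eta_{R}u_{1},\dotsc,\eta_{R}u_{n-1})$.
Inverting $p$, we obtain
\[
X:=C/(\eta_{R}u_{1},\dotsc,\eta_{R}u_{n-1})[1/p]
\simeq E[1/p]\wedge_{R'}e'[1/p].
\]
Since $C$ is compact over $E$ through $\eta_{R}$, each $\pi_{i}X$ is
finite dimensional over $Q$. So $X_{*}$ has finite length over
$E_{*}[1/p]$ acting through $\eta_{L}$.

Let $\ideal{n}=(u_{1},\dotsc,u_{n-1})\subset E_{*}[1/p]$. The
localization $\cat{O}$ of $E_{*}[1/p]$ at $\ideal{n}$ is regular local
of dimension $n-1$. The preimage $\ideal{q}$ of $\ideal{n}$ in $R'_{*}$
is the kernel of $R'_{*}\to Q[u]$. Compactness of $e'$ makes $Q[u]$
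finite over $R'_{*}$. So the localization of $R'_{*}$ at $\ideal{q}$ is
regular of dimension $r-1$. Let $z_{1},\dotsc,z_{r-1}$ be a regular
system of parameters for it.

The module $e'[1/p]_{\ideal{q}}$ has even homotopy, free over the
residue field of $\ideal{q}$. It is therefore a finite sum of even
suspensions of $R'_{\ideal{q}}/(z_{1},\dotsc,z_{r-1})$. Consequently
$X_{\ideal{n}}$ is a nonzero sum of suspensions of
$E[1/p]_{\ideal{n}}/(z_{1},\dotsc,z_{r-1})$. Since it has finite
length, the $z_{i}$ generate an ideal of $\cat{O}$ primary to the
maximal ideal, and so $r-1\geq n-1$. Hence $r=n$, the $z_{i}$ are a
regular sequence in $\cat{O}$, and
\[
\pi_{*}X_{\ideal{n}}\cong\cat{O}\otimes_{R'_{*}}Q[u].
\]

Let $X^{H}$ be the summand of $X$ that comes from the factor $H$ of
$C$. On $H$ we have $\eta_{L}=\eta_{R}$, so $X^{H}$ is supported at
$\ideal{n}$ and is a summand of $X_{\ideal{n}}$. By the last display,
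$\pi_{*}X^{H}$ is generated over $\cat{O}$ by the image of $1$. That
class is killed by each $\eta_{L}u_{i}=\eta_{R}u_{i}$. So
$\pi_{*}X^{H}$ is a quotient of $Q[u^{\pm1}]$, and it is nonzero
because of the augmentation. Since $X^{H}$ is the fiber of $H$ at
$\ideal{n}$, we conclude that $\chi(H)=1$.
\end{proof}

Theorem~\ref{thm-connective} follows from
Proposition~\ref{prop-connective} and Theorem~\ref{thm-simple}.

\section{Examples}\label{sec-examples}

We collect some consequences, beginning with the mass formula.

\begin{theorem}\label{thm-mass}
Suppose $R$ is a commutative $S$-algebra of fp type exactly $n$, with
$\pi_{0}R=\Z_{p}$ and $\ghdim R<\infty$. Then $R_{*}\otimes\Q$ is
polynomial over $\Q_{p}$ on generators of degrees
$2w_{1},\dotsc,2w_{n}$. If
$L_{K(n)}R\simeq\prod_{i}E(k_{i},\Gamma_{i})^{hG_{i}}$, then
\[
\sum_{i}\frac{[k_{i}:\F_{p}]}{|G_{i}|}
=\frac{\prod_{j=1}^{n-1}(p^{j}-1)}{w_{1}\dotsm w_{n}}.
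\]
\end{theorem}

\begin{proof}
The first statement follows from Lemma~\ref{lem-polynomial} and
Proposition~\ref{prop-connective}. Put
$h_{j}(t)=\sum_{i}\len\pi_{i}(V_{j}\wedge R)\,(-t)^{i}$. The long exact
sequences give
\begin{align*}
h_{1}(t)&=a_{0}\prod_{i}(1-t^{2w_{i}})^{-1}+(1-t)\rho_{0}(t),\\
h_{j+1}(t)&=\bigl(1-t^{2a_{j}(p^{j}-1)}\bigr)h_{j}(t)+(1-t)\rho_{j}(t),
\qquad 1\leq j<n.
\end{align*}
Here $\rho_{j}$ records the kernel of $f_{j}$, so its coefficients are
$O(i^{n-j-1})$ by~\eqref{eq-growth}. It follows that
\[
\lim_{t\to1^{-}}(1-t^{2})h_{n}(t)
=a_{0}\dotsm a_{n-1}\,
\frac{\prod_{j=1}^{n-1}(p^{j}-1)}{w_{1}\dotsm w_{n}}.
\]

For a compact module $M$ over $A=L_{K(n)}R$, let $\nu(M)$ be twice the
average of $(-1)^{i}\len\pi_{i}(V\wedge M)$ over a period. The limit
above is $\nu(A)$. We may compute it after extension to an
algebraically closed field $L$, taking lengths over $W(L)$. The factor
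$E(k,\Gamma)^{hG}$ then becomes a product of $[k^{G}:\F_{p}]$ copies of
$B=E(L)^{hG_{0}}$.

Meier, Naumann and Noel~\cite[Appendix~B]{CMNN} prove that the transfer
$K_{0}(E_{n})\to K_{0}(E_{n}^{hG_{0}})$ is rationally surjective. Since
$K_{0}(E_{n})=\Z$, this and~\eqref{eq-descent} give
$[E(L)]=|G_{0}|\,[B]$ in $K_{0}(B)\otimes\Q$. The function $\nu$ is
additive on exact triangles, and $\nu(E(L))=a_{0}\dotsm a_{n-1}$. So
our factor contributes $a_{0}\dotsm a_{n-1}[k^{G}:\F_{p}]/|G_{0}|$ to
$\nu(A)$. Finally, $[k^{G}:\F_{p}]/|G_{0}|=[k:\F_{p}]/|G|$.
\end{proof}

The $p$-completion of $tmf$ has finite global dimension by the
criterion of~\cite[Section~2]{HL}, using~\cite{Mat2} when $p=2$. Its
weights are $4$ and $6$, so its mass is $(p-1)/24$, as Eichler and
Deuring found for supersingular elliptic curves. At height one the
mass formula leads to a complete answer.

\begin{corollary}
If $n=1$ in Theorem~\ref{thm-mass}, then $R$ is the connective cover of
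a single higher real $K$-theory. Over an algebraically closed field
this theory becomes $E(L)^{h\mu_{w}}$, where $w=w_{1}$ divides $p-1$
for $p$ odd and divides $2$ for $p=2$. In particular, at the prime $2$,
$R$ is a form of $ku$ or $ko$.
\end{corollary}

\begin{proof}
Write $A=L_{K(1)}R$ and $A_{L}\simeq\prod E(L)^{hG_{i}}$ as
in~\eqref{eq-geometric}. Each $G_{i}$ is a finite subgroup of
$\Z_{p}^{\times}$. The proof of Proposition~\ref{prop-connective} shows
that the generator of $R_{*}\otimes\Q$ maps to a nonzero multiple of
$u^{w}$ in each factor. So $|G_{i}|$ divides $w$. As
$\sum1/|G_{i}|=1/w$, there is only one factor and its group is
$\mu_{w}$.

Let $a$ be the connective cover of $A$. The map $R\to a$ is then a
rational equivalence, and $a$ is compact over $R$ by
Lemma~\ref{lem-perfect}. Its categorical dimension in
$\pi_{0}R=\Z_{p}$ is therefore $1$, so the trace $a\to R$ splits the
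unit. Write $a\simeq R\vee Z$. Then $Z$ is $K(1)$-acyclic, so
$Z\to a\to A$ is null. But $a\to A$ is injective on homotopy, and so
$Z=0$.
\end{proof}

Each $S$-algebra in Theorem~\ref{thm-local} has a definite global
dimension, and the smallest possible value detects tameness.

\begin{proposition}
Suppose $A=E(k,\Gamma)^{hG}$ is a higher real $K$-theory. If $p$ does
not divide $|G_{0}|$, then $\gldim A=\ghdim A=n$. Otherwise
$\ghdim A\geq n+1$.
\end{proposition}

\begin{proof}
Write $E=E(k,\Gamma)$. In the first case $G$ acts faithfully on the
residue field $k[u^{\pm1}]$. So $A_{*}=E_{*}^{G}$ is regular of
dimension $n$, and the result follows from~\cite[Section~2]{HL}.

In the second case choose $g\in G_{0}$ of order $p$, and let
$K=E/(p,u_{1},\dotsc,u_{n-1})$. This is compact over $A$. The
projection $\partial\colon K\to\Sigma^{n}E$ to the top cell is a
nonzero composite of $n$ ghosts. The $E$-modules $K$ and $g^{*}K$ are
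equivalent, so there is a $g$-semilinear equivalence
$\gamma\colon K\to K$ fixing $1$. Since $g$ acts trivially on
$k[u^{\pm1}]$, the map $\gamma-1$ is a ghost in $\cat{D}(A)$.
By~\eqref{eq-descent}, the group of $A$-module maps
$K\to\Sigma^{n}E$ is the direct sum over $h\in G$ of the groups of
$h$-semilinear maps. The maps $\partial\gamma$ and $\partial$ lie in
different summands, so $\partial(\gamma-1)\neq0$.
\end{proof}

Theorem~\ref{thm-local} also excludes all ramification over a
Lubin--Tate theory.

\begin{corollary}\label{cor-etale}
A commutative $E_{n}$-algebra whose homotopy is finitely generated as
an $E_{n*}$-module has finite global dimension if and only if it is
\'etale over $E_{n}$.
\end{corollary}

\begin{proof}
An \'etale algebra has regular homotopy. Conversely, an algebra of
finite global dimension is a product of factors $E(k,\Gamma)^{hG}$ by
Theorem~\ref{thm-local}. The map $E_{n}\to E(k,\Gamma)$ is
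$G$-invariant, which forces $G_{0}=1$. So the factor is the Lubin--Tate
theory of $k^{G}$, which is \'etale over $E_{n}$.
\end{proof}

For example, the group ring $A=KU_{p}[C_{p}]$ has infinite global
dimension. Nevertheless its residue field $KU/p$ is a compact
$A$-module. Indeed, $KU/p$ is an associative algebra whose Tate
spectrum for the trivial action of $C_{p}$ vanishes, so it is a retract
of its smash product with a finite skeleton of $EC_{p+}$. Thus Serre's
criterion fails for periodic ring spectra: finite global dimension
cannot be tested on the residue field. See~\cite{VR} for a notion of
regularity based on residue fields.

Commutativity is needed in Theorem~\ref{thm-local}, since $K(n)$ has
global dimension $0$. So is local finiteness, since the completed
polynomial algebra $E_{n}[[t]]$ has global dimension $n+1$. In that
example, a Hopf algebra $H$ as in Section~\ref{sec-points} is exterior
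on one generator and has Euler characteristic $0$, so our method does
not apply. We end by asking whether such examples are the only others.

\begin{question}
Suppose $A$ is a $K(n)$-local commutative $S$-algebra of finite global
dimension, and $A_{*}$ is a complete Noetherian local ring with
$\pi_{0}A$ having finite residue field. Does $A$ have a finite Galois
extension whose homotopy is a power series ring over that of a
Lubin--Tate theory?
\end{question}

\end{document}
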